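\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Higher Steklov eigenvalue optimization]{Higher Steklov eigenvalue optimization on surfaces of arbitrary topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we study the supremum $\sigma_k^*$, over all metrics on a compact surface with boundary, of the $k$-th Steklov eigenvalue times the boundary length. We prove that on every such surface $\sigma_k^*=\sigma_{k-1}^*+2\pi$ for all sufficiently large $k$. Thus all but finitely many of the optimization problems are solved by attaching round disks to a single maximizing sequence. For a sphere or projective plane with $m$ holes we show that this identity holds, and that $\sigma_k^*$ is not attained, as soon as $k$ exceeds a universal multiple of $m$. For the sphere the linear dependence on $m$ is optimal. The main step is a universal local bound on the boundary length of a metric which maximizes any Steklov eigenvalue in its conformal class.
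\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how the sharp upper bound for the $k$-th Steklov eigenvalue of a surface depends on $k$ once $k$ is large. Let $M$ be a compact connected surface with nonempty boundary, not necessarily orientable. The Steklov eigenvalues $0=\sigma_0<\sigma_1\leq\sigma_2\leq\cdots$ of a metric $g$ are the numbers $\sigma$ for which some nonzero harmonic function satisfies $\p_\nu u=\sigma u$ on $\p M$. We set
\[
   \sigma_k^*(M)=\sup_g\, \sigma_k(g)L_g(\p M),
\]
and we write $\sigma_k^*(M,[g])$ for the supremum over a conformal class.

For the disk $\sigma_k^*=2\pi k$, by the work of R. Weinstock \cite{W}, of J. Hersch, L. Payne, and M. Schiffer \cite{HPS}, and of A. Girouard and I. Polterovich \cite{GP}. A. Fraser and R. Schoen \cite{FS4} showed that this value is not attained for any $k\geq2$ (see also \cite{V}). For the annulus and the M\"obius band they had found $\sigma_1^*$ in \cite{FS3}. At the end of \cite{FS4} they suggested that on these two surfaces the higher eigenvalues also have no maximizers, and that each higher supremum is obtained from the previous one by attaching a disk. The corresponding statements for the Laplacian are known on the sphere \cite{KNPP} and the projective plane \cite{K2}.

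For a general surface the known results are inequalities. Attaching a disk gives $\sigma_k^*\geq\sigma_{k-1}^*+2\pi$. M. Karpukhin \cite{K1} proved that $\sigma_k^*\leq2\pi(k+\gamma+m-1)$ for an orientable surface of genus $\gamma$ with $m$ boundary components, and V. Medvedev \cite{M} gave an upper bound in the nonorientable case. These bounds leave open the possibility that new and better configurations keep appearing as $k$ grows. Our main result is that this never happens.

\begin{theorem} \label{theorem:main}
Let $M$ be a compact connected surface with nonempty boundary. There are numbers $k_0(M)$ and $e(M)$ such that
\[
   \sigma_k^*(M)=2\pi k+e(M) \quad\mbox{for all } k\geq k_0(M).
\]
\end{theorem}

In particular the gap condition under which R. Petrides \cite{P} constructs maximizing metrics fails on every surface for all large $k$. It was asked in \cite[Open Question 5.36]{CGGS} when that condition holds. For a class of surfaces which includes all planar domains we prove more.

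\begin{theorem} \label{theorem:planar}
There is a universal constant $C$ with the following property. If $M$ is a sphere or a projective plane with $m\geq1$ disks removed and $k>Cm$, then $\sigma_k^*(M)=\sigma_{k-1}^*(M)+2\pi$, and $\sigma_k^*(M)$ is not attained by a smooth metric.
\end{theorem}

For the sphere with $m$ holes one must have $k_0(M)\geq 2(m-1)/9$, so the order of this threshold is optimal (Remark \ref{remark:sharp}). We do not compute $e(M)$, and our constants come from compactness arguments. For other topological types we prove nonattainment only under an extra hypothesis (Remark \ref{remark:open}).

Both theorems rest on estimates which are uniform in the topology, the conformal class, and $k$. The first of these is the following.

\begin{theorem} \label{theorem:local}
There is a universal constant $C$ with the following property. Suppose that $g$ attains $\sigma_k^*(M,[g])$ and that $\sigma_k(g)=1$. If the half disk $\{|z|<2,\ \im z\geq0\}$ is conformally embedded in $M$ with its diameter in $\p M$, then the segment $[-1,1]$ has $g$-length at most $C$. In particular, in each conformal class $\sigma_k^*(M,[g])$ is attained for only finitely many $k$.
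\end{theorem}

In Section \ref{section:maximizers} we show that a part of a maximizer which carries $j$ eigenvalues below $1$ must have boundary length at least $2\pi j$, up to the cost of cutting it out. In Section \ref{section:limits} we use this to show that maximizers can concentrate only by forming round disks.

Section \ref{section:removal} contains the main new idea, which is a way of showing that it is strictly profitable to pinch off a nearly round disk. Let $v$ be a vector-valued harmonic function and $B$ a complex function, both of unit length on $\p M$. Their Dirichlet energies satisfy
\begin{equation} \label{equation:product}
   E(vB)=E(v)+E(B)-\int_M(1-|v|^2)|\nabla B|^2.
\end{equation}
We take $v$ to be a test map for $\sigma_{k-1}^*$ and $B$ to be essentially the coordinate of the disk. The last term is then of first order in the size of the disk, while the errors are of second order. This leads to Theorem \ref{theorem:local}.

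In Section \ref{section:rectangles} we study the long rectangles which appear when the conformal class degenerates. Finally, in Section \ref{section:proofs} we prove Theorems \ref{theorem:main} and \ref{theorem:planar}, using the gluing theorems of \cite{FS4}.

\section{Maximizing metrics in a conformal class} \label{section:maximizers}

In this section we derive two consequences of maximality. Fix a conformal class on $M$. For a signed measure $\mu$ on $\p M$ with bounded density let
\[
   Q_\mu(f)=E(f)-\int_{\p M}|f|^2\,d\mu, \qquad E(f)=\int_M|\nabla f|^2.
\]
For a relatively open set $U\subset M$, let $\ind_\mu(U)$ be the index of $Q_\mu$ on the space of $W^{1,2}$ functions which vanish almost everywhere outside $U$. If $\mu$ is the length measure of $g$, then $\sigma_k(g)\geq1$ if and only if $\ind_\mu(M)\leq k$. Hence
\begin{equation} \label{equation:sup}
   \sigma_k^*(M,[g])=\sup\{\mu(\p M):\ \mu\geq0,\ \ind_\mu(M)\leq k\},
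\end{equation}
and $\sigma_0^*=0$. Bounded densities and smooth positive densities give the same supremum (see \cite[Section 2.1]{V}). We will use the following known results.

\begin{theorem}[{\cite[Theorem 2]{P}; see also \cite{V}}] \label{theorem:petrides}
For $k\geq1$ we have $\sigma_k^*(M,[g])\geq\sigma_{k-1}^*(M,[g])+2\pi$. If the inequality is strict, then $\sigma_k^*(M,[g])$ is attained by a smooth metric.
\end{theorem}

\begin{proposition}[{\cite[Proposition 2.8]{FS1}}] \label{prop:map}
If $g$ attains $\sigma_k^*(M,[g])$, then there are $k$-th eigenfunctions $u_1,\ldots,u_n$ such that $u=(u_1,\ldots,u_n)$ satisfies $|u|=1$ on $\p M$.
\end{proposition}

By a {\em maximizer} we mean a surface with a smooth metric which attains $\sigma_k^*(M,[g])$ for some $k\geq1$, scaled so that $\sigma_k=1$. We denote its length measure by $\mu$, put $L=\mu(\p M)$, and drop the subscript $\mu$. By Theorem \ref{theorem:petrides},
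\begin{equation} \label{equation:gap}
   \ind(M)=k, \qquad \sigma_j^*(M,[g])\leq L-2\pi(k-j)\quad\mbox{for } 0\leq j\leq k.
\end{equation}

A {\em cut-off function} is a Lipschitz function $\chi:M\to[0,1]$. The next lemma extends (\ref{equation:sup}) to signed measures and Dirichlet conditions. A reduction from signed to nonnegative potentials on closed manifolds appears in \cite{GNS}.

\begin{lemma} \label{lemma:localization}
Let $\nu$ be a signed measure on $\p M$ with bounded density, let $\chi$ be a cut-off function, and suppose that $\ind_\nu(\{\chi>0\})\leq j$. Then $-Q_\nu(\chi)\leq\sigma_j^*(M,[g])$.
\end{lemma}

\begin{proof}
Fix a smooth positive measure $\lambda\geq|\nu|$ on $\p M$ and an even integer $p\geq 4$. Consider the functional $Q_\nu(w)+\frac2p\int w^p\,d\lambda$ on functions which vanish outside $\{\chi>0\}$. It does not increase when $w$ is replaced by $\min(|w|,1)$, so it has a minimizer with $0\leq w\leq1$. Let $\nu'=w^p\lambda$. For smooth $f$, variation in the direction $wf^2$ gives $Q_\nu(w,wf^2)=-\int f^2\,d\nu'$. Therefore
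\[
   Q_\nu(wf)=\int_Mw^2|\nabla f|^2-\int_{\p M}f^2\,d\nu'\leq Q_{\nu'}(f),
\]
and so $\ind_{\nu'}(M)\leq j$. Taking $f=1$ we obtain
\[
   \sigma_j^*(M,[g])\geq\nu'(\p M)=-Q_\nu(w)\geq-Q_\nu(\chi)-\tfrac2p\lambda(\p M).
\]
Now let $p\to\infty$.
\end{proof}

On a maximizer we define
\[
   \cost(\chi)=E(\chi)+\int_{\p M}(1-\chi^2)\,d\mu=L+Q(\chi).
\]

\begin{corollary} \label{cor:cost}
Let $\chi$ be a cut-off function on a maximizer.
\begin{enumerate}
\item[(i)] $\ind(\{\chi>0\})\geq k-\cost(\chi)/2\pi$.
\item[(ii)] If $\chi=0$ on an open set $U$, then $2\pi\ind(U)\leq\cost(\chi)$.
\item[(iii)] Let $\chi'$ be a cut-off function with $\chi\chi'=0$, supported in a region which embeds conformally in $\overline\D$ with its part of $\p M$ going into $\p\D$. Then $-Q(\chi')\leq2\pi j\leq\cost(\chi)$ for some integer $j$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Lemma \ref{lemma:localization} and (\ref{equation:gap}). Part (ii) follows from (i), since $\ind(U)+\ind(\{\chi>0\})\leq k$. For (iii) take $j=\ind(\{\chi'>0\})$, and apply (ii) on $M$ and Lemma \ref{lemma:localization} on the disk, where $\sigma_j^*=2\pi j$.
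\end{proof}

We will also need a dual form of (\ref{equation:sup}). Like Proposition \ref{prop:map}, it comes from the Hahn--Banach theorem.

\begin{lemma} \label{lemma:dual}
Let $X$ be a closed subspace of codimension at most $j$ in the space of harmonic $W^{1,2}$ functions on $M$. There is a harmonic function $v:M\to\ell^2$ with components in $X$ such that $|v|=1$ almost everywhere on $\p M$ and $E(v)\leq\sigma_j^*(M,[g])$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_j^*(M,[g])$. Let $\mathcal C\subset L^1(\p M)\times\R$ be the convex cone of pairs $(\sum f_a^2,t)$, where $\{f_a\}$ is a finite family in $X$ and $t\geq\sum E(f_a)$. Suppose that $(1,\sigma)\notin\overline{\mathcal C}$. Then there are $\alpha\geq0$ and a signed measure $\nu$ with bounded density such that $\int f^2d\nu\leq\alpha E(f)$ on $X$ and $\nu(\p M)>\alpha\sigma$. After increasing $\alpha$ slightly and rescaling we may take $\alpha=1$. Since harmonic extension decreases $Q_\nu$, we then have $\ind_\nu(M)\leq j$. This contradicts Lemma \ref{lemma:localization} with $\chi=1$.

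Thus there is a sequence of finite families with $\sum f_a^2\to1$ in $L^1(\p M)$ and $\limsup\sum E(f_a)\leq\sigma$. The positive operators $\sum f_a\otimes f_a$ on $X$ have bounded trace, so a subsequence converges weak-$*$ in the trace class to an operator $\sum v_a\otimes v_a$. For bounded $\phi$ the form $f\mapsto\int_{\p M}\phi f^2$ is compact, and so $\sum v_a^2=1$ on $\p M$. The energy is lower semicontinuous, and we may take $v=(v_a)$.
\end{proof}

\section{Limits of maximizers} \label{section:limits}

In this section we study local limits of maximizers. Let $H$ be the closed upper half plane, and let $S=\R\times[0,\pi]$ with coordinates $(s,t)$. A {\em chart} is a conformal embedding in $M$ of a half disk in $H$, or of a {\em rectangle} $S(a,b)=(a,b)\times[0,\pi]$, which takes points of $\p H$ or $\p S$ to $\p M$. In a chart we denote the density of $\mu$ by $\rho$, so that the map of Proposition \ref{prop:map} satisfies $\p_\nu u=\rho u$. In a rectangle, $\mu[a,b]$ denotes the mass of $[a,b]\times\{0,\pi\}$. A {\em cross-cut} is a properly embedded arc, and a rectangle is {\em separating} if its cross-cuts $\{s\}\times[0,\pi]$ disconnect $M$.

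A {\em blow-up sequence} on $H$ or $S$ is a sequence of maximizers $(M_i,\mu_i)$ with charts whose domains exhaust $H$ or $S$, such that $\mu_i$ converges weakly to a locally finite measure $\mu_\infty$. The topology, the conformal class, and $k$ may all depend on $i$. The substitution $z=x_0+e^{s+it}$ turns a blow-up sequence on $H$ into one on $S$ with separating rectangles. We say that $\mu_\infty$ is {\em round} if it is the pull-back of $d\theta$ by a conformal equivalence with the unit disk. We pass to subsequences without comment.

\subsection{Compactness}
The first lemma adapts the argument of \cite{FS2} to maps which may have infinite energy.

\begin{lemma} \label{lemma:liouville}
Let $u:H\to\ell^2$ be smooth, harmonic, and nonconstant with $|u|\leq1$, and suppose that $|u|=1$ and $\p_\nu u=\rho u$ on $\R$. Then $\rho=|F'|$ for a holomorphic function $F:H\to\overline\D$ with $|F|=1$ on $\R$, and $\int_\R\rho\geq2\pi$.
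\end{lemma}

\begin{proof}
First note that an entire function $q$ with $|q(x+iy)|\leq C|y|^{-n}$, $n\geq1$, is zero. Indeed, for real $x_0$ the function $((z-x_0)^2-r^2)^nq$ is bounded by $C(2r)^n$ on $|z-x_0|=r$, and letting $r\to\infty$ gives $q(x_0)=0$.

The holomorphic function $u_z\cdot u_z$ is real on $\R$, and is $O(y^{-2})$ by the interior estimates. After reflection we conclude that it vanishes. Thus $u$ is conformal and $|u_x|=\rho$ on $\R$, where $\rho>0$ by the Hopf lemma. On $\R$ we have
\[
   u_{xy}=-\rho'u-\rho u_x,\qquad u_{xx}\cdot u=-\rho^2,\qquad u_{xx}\cdot u_x=\rho\rho',
\]
so $u_{xx}\cdot u_{xy}=0$. Hence $u_{zz}\cdot u_{zz}$ is real on $\R$, and it vanishes for the same reason. This gives $|u_{xx}|^2=(\rho')^2+\rho^4$, which means that $u_{xx}$ lies in the span of $u$ and $u_x$. Therefore $u(\R)$, and hence $u(H)$, lies in a plane through the origin. We may identify $u$ with a holomorphic function $F$.

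If $\int\rho<2\pi$, then $F$ omits a value $\xi\in\p\D$ on $\R$. The function $i(\xi+F)/(\xi-F)$ then extends to an entire function which preserves the upper and lower half planes, so it is linear. In that case $\int\rho=2\pi$, a contradiction.
\end{proof}

\begin{lemma} \label{lemma:compactness}
The limit of a blow-up sequence is the sum of a density $\rho_\infty$ and a discrete set of atoms whose masses are multiples of $2\pi$. Away from the atoms $\rho_i\to\rho_\infty$ smoothly, and either $\rho_\infty>0$ there or $\rho_\infty\equiv0$.
\end{lemma}

\begin{proof}
Let $u_i$ be the maps of Proposition \ref{prop:map}. Suppose that $\rho_i$ is bounded near a boundary point. Since $|u_i|\leq1$, the Neumann condition bounds $\nabla u_i$ locally in every $L^q$ with $q<\infty$. The function $1-|u_i|^2$ vanishes on the boundary, has Laplacian $-2|\nabla u_i|^2$, and has normal derivative $-2\rho_i$. It follows that $\rho_i$ is bounded in $C^\alpha$. Applying the Schauder estimates to these two equations in turn, we bound all derivatives of $u_i$ independently of the dimension of the target.

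We may embed the targets isometrically in $\ell^2$ so that, at a fixed interior point, the derivatives of $u_i$ of any given order lie in a finite dimensional subspace independent of $i$. A subsequence then converges in the interior, and smoothly up to the boundary wherever $\rho_i$ is locally bounded.

Now suppose that $\mu_\infty(\{p\})<2\pi$, and choose a closed interval $I$ about $p$ with $\mu_\infty(I)<2\pi$. If $\max_I\rho_i\operatorname{dist}(\cdot,\p I)$ were unbounded, then rescaling at a maximum point so that $\rho_i=1$ there would give a limit which contradicts Lemma \ref{lemma:liouville}. So the convergence is smooth near $p$. The alternative for $\rho_\infty$ follows from the Hopf lemma for the limit of $|u_i|^2$.

Finally, at an atom $p$ we apply Corollary \ref{cor:cost}(iii) to logarithmic cut-off functions with $\chi'=1$ near $p$ and $\chi=1$ outside a small neighborhood of $p$. Both $-Q(\chi')$ and $\cost(\chi)$ can be made arbitrarily close to $\mu_\infty(\{p\})$, which is therefore a multiple of $2\pi$.
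\end{proof}

\subsection{An index estimate for holomorphic functions}
We next show that a density of the form $|F'|$ carries one eigenvalue below $1$ for each $\pi$ of length. This is twice what Corollary \ref{cor:cost} allows. The measures $\lambda_\pm$ in the proof are the Clark measures \cite{C} of $F$.

\begin{lemma} \label{lemma:index}
Let $F:S\to\overline\D$ be nonconstant and holomorphic with $|F|=1$ on $\p S$, and let $\mu=|F'|\,ds$.
\begin{enumerate}
\item[(i)] For $a<b$ and $\tau>0$, the index of $Q_\mu$ on smooth functions supported in $S(a-\tau,b+\tau)$ is at least $\mu[a,b]/\pi-C(\tau)$.
\item[(ii)] If $\mu(\p S)<\infty$, then $F$ is a branched covering of the disk of finite degree $d$, and the index of $Q_\mu$ on compactly supported functions is at least $2d-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the coordinate $z=e^{s+it}\in H$. On $\R\setminus\{0\}$ write $F=e^{i\theta}$ and $\rho=\theta'>0$. Let $x_1,\ldots,x_N$ be the real points with $e^a\leq|x|\leq e^b$ at which $F=\pm1$, so that $N\geq\mu[a,b]/\pi-2$. Put $F_j=F(x_j)$ and $\rho_j=\rho(x_j)$. Consider the harmonic functions
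\[
   f_j=\im\frac{F-F_j}{z-x_j}.
\]
With $\mathcal L=\p_\nu-\rho$, the Cauchy--Riemann equations give on the real axis
\[
   f_j=\frac{\sin\theta}{x-x_j},\qquad \mathcal Lf_j=\frac{\cos\theta-F_j}{(x-x_j)^2}.
\]
Thus $f_l\,\mathcal Lf_j=\im\Psi_j/(x-x_l)$, where $\Psi_j=\frac12(F-F_j)^2/(z-x_j)^2$. The function $\Psi_j$ is bounded, holomorphic, and $O(|z|^{-2})$, so Cauchy's theorem gives $\int_\R f_l\,\mathcal Lf_j=\pi\re\Psi_j(x_l)$. For $f=\sum a_jf_j$ with $a_j$ real we obtain
\[
   I(f):=-\int_\R f\,\mathcal Lf=\frac\pi2\Big(\sum_j\rho_j^2a_j^2-8\sum_{F_j=1,\,F_l=-1}\frac{a_ja_l}{(x_j-x_l)^2}\Big).
\]

The functions $G_\pm=i(1\pm F)/(1\mp F)$ have positive imaginary part, so
\[
   G_\pm(z)=\mbox{const}+\int_{\R\cup\{\infty\}}\frac{1+xz}{x-z}\,d\lambda_\pm(x)
\]
for positive measures of mass $|\lambda_\pm|=(1-|F(i)|^2)/|1\mp F(i)|^2$. On the real axis $G_+=-\cot(\theta/2)$ and $G_-=\tan(\theta/2)$. If $F_j=\pm1$, the residue of $G_\pm$ and the derivative of $G_\mp$ at $x_j$ give
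\[
   (1+x_j^2)\lambda_\pm(\{x_j\})=\frac2{\rho_j},\qquad \int\frac{1+x^2}{(x-x_j)^2}\,d\lambda_\mp(x)=\frac{\rho_j}2.
\]
Let $h(x_j)=\rho_ja_j$, and let $h=0$ at all other points. It follows that
\begin{equation} \label{equation:graph}
   I(f)=\frac\pi2\iint_{x\neq y}\frac{(1+x^2)(1+y^2)}{(x-y)^2}\,(h(x)-h(y))^2\,d\lambda_+(x)\,d\lambda_-(y).
\end{equation}

We now prove (i). Before choosing the $x_j$ we multiply $F$ by a constant of modulus one so that $F(ie^a)$ and $F(ie^b)$ both lie in $\{|\re\zeta|\leq|\im\zeta|\}$. After a dilation we may take $b=0$. Then $|\lambda_+|/|\lambda_-|$ lies between $1/6$ and $6$. The kernel in (\ref{equation:graph}) is at least $1$. If we impose the linear condition $\int h\,d\lambda_+=0$, the Schwarz inequality gives
\begin{equation} \label{equation:negativity}
   I(f)\geq\frac\pi2\Big(|\lambda_-|\int h^2d\lambda_++|\lambda_+|\int h^2d\lambda_-\Big)\geq c\Big(\sum|a_j|\Big)^2
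\end{equation}
with $c>0$ universal. Write
\[
   f=\im\big((F-1)A_++(F+1)A_-\big),\qquad A_\pm=\sum_{F_j=\pm1}\frac{a_j}{z-x_j}.
\]
We require also that $A_+$ and $A_-$ vanish to order $J$ at $0$ and at $\infty$. For $|z|\geq e^{\tau/2}$, both $|f|$ and $|\mathcal Lf|$ are then at most $C(\tau)J|z|^{-J}\sum|a_j|$.

Let $\chi(s)$ be a standard smooth cut-off function which is supported in $(a-\tau,b+\tau)$ and equals $1$ on $[a-\tau/2,b+\tau/2]$. Then
\[
   Q_\mu(\chi f)=-I(f)-\int_\R(1-\chi^2)f\,\mathcal Lf+\int_H|\nabla\chi|^2f^2.
\]
If $J=J(\tau)$ is large, then by (\ref{equation:negativity}) the region $|z|>1$ contributes at most $I(f)/4$ to the last two terms. The map $z\mapsto-e^a/z$ exchanges the two ends and preserves both $I(f)$ and the conditions on $A_\pm$. So after one more linear condition the same bound holds for the region $|z|<e^a$. Thus $Q_\mu(\chi f)$ is negative definite on a space of dimension at least $N-4J-2$.

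In (ii) the measure $\lambda_+$ has finite support, so $F$ is rational and is a Blaschke product of some degree $d$. Rotate $F$ so that $F(0),F(\infty)\neq\pm1$, and use all $2d$ points $x_j$. Then $Q_\mu(f)=-I(f)$, which by (\ref{equation:graph}) is negative unless all the $h(x_j)$ are equal. Logarithmic cut-off functions at $0$ and $\infty$ complete the proof.
\end{proof}

\begin{proposition} \label{prop:round}
Suppose that a blow-up sequence on $S$ has limit $\mu_\infty=|F'|\,ds$, with $F$ as in Lemma \ref{lemma:index}, and that $\mu_\infty[-b,b]=O(e^b)$. Then $\mu_\infty$ is round. In particular, a nonzero limit on $H$ which has no atoms and satisfies $\mu_\infty([-r,r])=O(r)$ is round.
\end{proposition}

\begin{proof}
Lemma \ref{lemma:index}(i) with $\tau=1/4$ and Corollary \ref{cor:cost}(ii) give
\[
   2\mu_\infty[-b,b]\leq\mu_\infty[-b-\tfrac12,b+\tfrac12]+C
\]
for all $b>0$. If $\mu_\infty[-b,b]$ ever exceeded $C$, it would grow at least like $4^b$. So $\mu_\infty$ is finite, with mass $2\pi d$. Any compact set can now be cut out at a cost arbitrarily close to $2\pi d$. Lemma \ref{lemma:index}(ii) and Corollary \ref{cor:cost}(ii) then give $2d-1\leq d$, so $d=1$. The last statement follows by Lemma \ref{lemma:liouville}.
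\end{proof}

A {\em bubble of scale $\epsilon_i\to0$} at an atom $p$ is a sequence of boundary points $p_i\to p$ such that magnifying by $1/\epsilon_i$ about $p_i$ gives a blow-up sequence on $H$ with round limit. By Proposition \ref{prop:round}, every atom carries a bubble: we take $p_i$ to be a maximum point of $\rho_i$ near $p$, and $\epsilon_i=1/\rho_i(p_i)$.

\section{Removing a disk} \label{section:removal}

In this section we prove the main estimate and deduce Theorem \ref{theorem:local}. A sequence of half disk charts is called {\em visible} if, after the charts are scaled to have radius $1$, the densities converge smoothly to a positive limit. The {\em core} of a half disk of radius $1$ is the disk $|z-i/2|\leq1/4$. A bubble of scale $\epsilon_i$ gives visible half disks of radius $\epsilon_i$.

\subsection{The main estimate}
Let $(M_i,\mu_i)$ be maximizers. Let $\Omega_i\subset M_i$ be a closed topological disk bounded by arcs of $\p M_i$ and by finitely many disjoint cross-cuts, each of which separates $M_i$. Put $R_i=M_i\setminus\Omega_i$. We make the following assumptions.
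\begin{enumerate}
\item[(A1)] There is a cut-off function $\chi_i$ with $\chi_i=0$ on $\Omega_i$ and $\cost(\chi_i)<4\pi$.
\item[(A2)] A conformal coordinate $z$ identifies $\Omega_i$ with a subset of $\overline\D$ and takes $\Omega_i\cap\p M_i$ into $\p\D$. There is a finite set $P\subset\p\D$ such that each compact subset of $\overline\D\setminus P$ lies in $\Omega_i$ for large $i$, and $\mu_i\to d\theta$ smoothly on $\p\D\setminus P$.
\item[(A3)] There is a Lipschitz function $B_i:M_i\to\overline\D$ which has modulus one on $\p M_i$ and is locally constant on $R_i$. It equals $z$ on each compact subset of $\overline\D\setminus P$ for large $i$, and
\[
   \sup_{\Omega_i}|B_i-z|\to0,\qquad \delta_i:=\int_{\Omega_i}|\p_{\bar z}B_i|^2\to0.
\]
\end{enumerate}

\begin{proposition} \label{prop:removal}
Under these assumptions there are superharmonic functions $w_i\geq0$ on $M_i$ with the following properties for large $i$.
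\begin{enumerate}
\item[(i)] At the point $z=0$ we have $w_i(0)\leq C\delta_i$, where $C$ depends only on $P$.
\item[(ii)] For any visible sequence of half disks in $R_i$ we have $w_i\geq c$ on the cores, where $c>0$ depends only on the limiting density.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em Step 1: a negative direction belonging to the disk.} As in Lemma \ref{lemma:compactness}, the maps $u_i$ converge smoothly on $\overline\D\setminus P$ to a bounded harmonic function $u$ with $\p_\nu u=u$ and $|u|=1$ on $\p\D\setminus P$. The points of $P$ are removable, so $u$ is a linear isometry. Thus for $p\in P$ the Steklov eigenfunctions $u(p)\cdot u_i$ of $M_i$ converge to $\re(\bar pz)$.

Let $\eta>0$ be a small number, to be fixed in Step 3. Let $\phi$ equal $\eta+|z|^2$ outside the $\eta^2$-neighborhood of $P$, and equal $(1+\eta)\re(\bar pz)$ within distance $\eta^2/2$ of each $p\in P$. In between we interpolate with a standard smooth cut-off function. The two expressions agree at $p$, so $|\nabla\phi|\leq C$ and $|\Delta\phi|\leq C\eta^{-2}$. Define $\phi_i$ in the same way with $u(p)\cdot u_i$ in place of $\re(\bar pz)$. Since the cross-cuts separate, each component of $R_i$ is attached near a single $p\in P$. We extend $\phi_i$ over it as $(1+\eta)u(p)\cdot u_i$. Put
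\[
   \ell_i(f)=Q(f,\phi_i)=-\int f\Delta\phi_i+\int_{\p\D}f\,(\p_\nu\phi_i-\rho_i\phi_i)\,d\theta.
\]
Both integrands are supported in a fixed compact set $K\subset\overline\D\setminus P$, where their coefficients converge uniformly. Let $\ell(f)=Q_{d\theta}(f,\phi)$ be the limiting functional. Since $Q_{d\theta}(\phi)=-4\pi\eta+O(\eta^2)$, we have $Q(\phi_i)\leq-\eta$ for large $i$.

The reason for this choice of $\phi$ is that $\ell$ nearly annihilates $zf$ for every harmonic function $f$ on $\D$ with $L^2$ boundary values. Indeed $4\int_\D zf=\int_{\p\D}zf$, so $\eta+|z|^2$ would give the value $-\eta\int_{\p\D}zf$. The $L^2$ norm of $f$ on each circle $|z|=r$ is at most its norm on $\p\D$, so by the Schwarz inequality the modification near $P$ contributes at most $C\eta\|f\|_{L^2(\p\D)}$. Hence
\begin{equation} \label{equation:ell}
   |\ell(zf)|\leq C\eta\,\|f\|_{L^2(\p\D)}.
\end{equation}

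{\em Step 2: balancing.} Let $\Phi_a(z)=(z-a)/(1-\bar az)$. The map $a\mapsto\ell(\Phi_a)$ vanishes at $0$, because $z$ is an eigenfunction of the unit disk with eigenvalue $1$. Its derivative at $0$ is $a\mapsto-a\ell(1)+\bar a\ell(z^2)$. This is invertible, since $\ell(1)=-2\pi+O(\eta)$ and $\ell(z^2)=O(\eta)$. So there are $a_i\to0$ with $\ell_i(\Phi_{a_i}\circ B_i)=0$. We replace $B_i$ by $\Phi_{a_i}\circ B_i$. It maps $\p\Omega_i$ to the unit circle with degree one, so its Jacobian has integral $\pi$. Thus
\begin{equation} \label{equation:balanced}
   \ell_i(B_i)=0,\qquad E(B_i)=2\pi+4\int|\p_{\bar z}B_i|^2\leq2\pi+5\delta_i.
\end{equation}

Let $\omega_i$ be the harmonic measure of $M_i$ at $z=0$. We claim that for large $i$ and all harmonic $f\in W^{1,2}(M_i)$,
\begin{equation} \label{equation:ell-i}
   |\ell_i(fB_i)|\leq C\eta\,\|f\|_{L^2(\omega_i)},
\end{equation}
with $C$ independent of $\eta$. To see this, let $f_i$ be any sequence of norm $1$. Then $f_i^2$ is dominated by a positive harmonic function with value $1$ at $0$. So $f_i$ is bounded in $L^2$ on compact subsets of $\overline\D\setminus P$ and of $\p\D\setminus P$. A weak limit $f$ is harmonic and $f^2$ has a harmonic majorant with value $1$ at $0$, so $\|f\|_{L^2(\p\D)}^2\leq2\pi$. By Green's formula the boundary values of $f_i$ converge weakly to those of $f$ away from $P$. Therefore $\ell_i(f_iB_i)\to\ell(zf)$ along a subsequence, and the claim follows from (\ref{equation:ell}).

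{\em Step 3: the test map.} Consider the Steklov problem on each component of $R_i$ with the Dirichlet condition on its cross-cut. Let $N_i$ be the span of the eigenfunctions with eigenvalue less than $1$, extended by zero. By (A1) and Corollary \ref{cor:cost}(i), $\dim N_i\geq k_i-1$. The function $\phi_i$ is $Q$-orthogonal to $N_i$, and $Q(\phi_i)<0$. So $\dim N_i=k_i-1$, and $N_i\oplus\R\phi_i$ is a maximal negative subspace. It follows that
\[
   Q^+(f):=Q(f)+\frac{|\ell_i(f)|^2}{|Q(\phi_i)|}\geq0
\]
for every real or complex $f$ which is $Q$-orthogonal to $N_i$.

By Lemma \ref{lemma:dual} and (\ref{equation:gap}) there is a harmonic function $v=(v_a):M_i\to\ell^2$, with components $Q$-orthogonal to $N_i$, such that $|v|=1$ on $\p M_i$ and $E(v)\leq L_i-2\pi$. We set $w_i=1-|v|^2$, which is nonnegative and superharmonic. Since $B_i$ is constant on each component of $R_i$, the functions $v_aB_i$ are also $Q$-orthogonal to $N_i$.

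Testing $\Delta v_a=0$ against $v_a(|B_i|^2-1)$, which vanishes on $\p M_i$, gives $E(v_aB_i)=E(v_a)+\int v_a^2|\nabla B_i|^2$. Summing over $a$ proves (\ref{equation:product}). The Harnack inequality for the functions $1-v\cdot e$, where $|e|=1$, shows that $w_i\geq c\,w_i(0)$ on $|z|\leq1/2$ with $c>0$ universal. Using (\ref{equation:balanced}) we obtain
\[
   \sum_aQ(v_aB_i)=E(v)+E(B_i)-L_i-\int w_i|\nabla B_i|^2\leq5\delta_i-c\,w_i(0).
\]
By (\ref{equation:balanced}) and (\ref{equation:ell-i}),
\[
   \sum_a|\ell_i(v_aB_i)|^2\leq C\eta^2\int|v-v(0)|^2\,d\omega_i=C\eta^2w_i(0).
\]
Combining these estimates with $|Q(\phi_i)|\geq\eta$, we have
\begin{equation} \label{equation:key}
   0\leq\sum_aQ^+(v_aB_i)\leq5\delta_i-(c-C\eta)\,w_i(0).
\end{equation}
We fix $\eta$ with $C\eta\leq c/2$. This proves (i).

{\em Step 4: the lower bound.} Let $\psi\geq0$ be a fixed smooth function with compact support in the unit half disk, not identically zero on the diameter. We regard it as a function on the visible half disk in $R_i$. Let $\psi'$ be its projection to $N_i$ in $L^2(\mu_i)$, which is also its $Q$-orthogonal projection. Then $\ell_i(\psi-\psi')=0$, and
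\[
   Q^+(\psi-\psi')=Q(\psi)-Q(\psi')\leq E(\psi).
\]
On the support of $\psi$ the function $B_i$ is a constant of modulus one. The Schwarz inequality for $Q^+$ and (\ref{equation:key}) therefore give
\[
   \sum_a|Q(v_a,\psi)|^2\leq5\delta_iE(\psi)\to0.
\]
Let $\zeta$ be a point of the core. The function $|v-v(\zeta)|^2$ is dominated by a positive harmonic function with value $w_i(\zeta)$ at $\zeta$. Integrating by parts, we find
\[
   \Big|Q(v,\psi)+v(\zeta)\int\psi\,d\mu_i\Big|\leq C\,w_i(\zeta)^{1/2}.
\]
Since $|v(\zeta)|^2=1-w_i(\zeta)$ and $\int\psi\,d\mu_i$ has a positive limit, this proves (ii).
\end{proof}

\subsection{Bubbles}
We will apply Proposition \ref{prop:removal} inside rectangles, with the help of two observations.

First, suppose that a rectangle contains a Euclidean half disk of radius $\epsilon'\leq1$ centered at a boundary point with abscissa $s'$. Let $w\geq0$ be superharmonic with $w\geq1$ on the core. Comparison with the Green function of the rectangle gives
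\begin{equation} \label{equation:barrier}
   w(s,t)\geq c\,\epsilon'e^{-|s-s'|}\sin t,
\end{equation}
provided that $s$ and $s'$ are at distance at least $2$ from the ends.

Second, we explain how to construct $B_i$. Suppose that a blow-up sequence on $S$ has a bubble of scale $\epsilon_i$ at abscissa $0$, or has a round limit, in which case we put $\epsilon_i=1$. Let $z$ be a conformal map of $S$ onto the disk in which this round measure becomes $d\theta$ in the limit. Then $\sin t\geq c\epsilon_i$ at $z=0$, and
\begin{equation} \label{equation:decay}
   |\nabla z|\leq C\epsilon_ie^{-|s|}
\end{equation}
outside a fixed neighborhood of the bubble, if there is one. The set $P$ consists of one point for a bubble and of two points for a round limit.

Starting from $B=z$, we make $B$ constant beyond each cross-cut in turn. Choose a collar of the cross-cut which is a rectangle of length $1$ or a half annulus with radii in ratio $2$. Suppose that $|\nabla B|\leq r$ after the collar is scaled to unit size, where $r$ is small. On the collar replace $B$ by $\xi\exp(\psi\log(B/\xi))$. Here $\xi$ is the value of $B$ at an endpoint of the cross-cut, and $\psi$ goes from $1$ on the inner side to $0$ on the cross-cut. Beyond the cross-cut put $B=\xi$. This preserves $|B|\leq1$ and the boundary condition $|B|=1$, and it contributes $O(r^2)$ to $\delta_i$.

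\begin{lemma} \label{lemma:bubble}
Suppose that the limit of a blow-up sequence on $S$ has an atom $p$ of mass $2\pi$ with a bubble of scale $\epsilon_i$.
\begin{enumerate}
\item[(i)] Suppose that the rectangles contain visible Euclidean half disks of radius $\epsilon_i'\leq1$ at distance $T_i$ from $p$. Assume that $T_i$ is bounded away from zero and that the centers are at distance at least $2$ from the ends. Then $\epsilon_i'e^{-T_i}=O(\epsilon_i)$. In particular, $\rho_\infty\equiv0$.
\item[(ii)] If the rectangles are separating and another atom has a bubble of scale $\epsilon_i'$, then $\epsilon_i'/\epsilon_i\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $p$ has abscissa $0$. For (i) let $\Omega_i$ be a small fixed half disk about $p$. A logarithmic cut-off function gives (A1), and $\delta_i=O(\epsilon_i^2)$ by (\ref{equation:decay}). Proposition \ref{prop:removal} and (\ref{equation:barrier}) give
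\[
   c\,\epsilon_i\epsilon_i'e^{-T_i}\leq w_i(0)\leq C\epsilon_i^2.
\]
If $\rho_\infty>0$ we could take $\epsilon_i'$ and $T_i$ to be constant, which is impossible since $\epsilon_i\to0$.

For (ii) choose a large $d$ such that there are no atoms with $|s|=d$. Let $\Omega_i$ be $[-d,d]\times[0,\pi]$ with small fixed half disks removed about the atoms other than $p$. Let $\chi_0(s)$ increase linearly from $0$ at $|s|=d$ to $1$ at $|s|=2d$. Let $\chi_i$ be the maximum of $\chi_0$ and of logarithmic cut-off functions with very small support which equal $1$ near the atoms other than $p$ in $|s|\leq2d$. Since $\rho_\infty\equiv0$, its cost is close to $2\pi+2\pi/d$, and so (A1) holds.

We make $B_i$ constant first beyond $|s|=d$ and then near the atoms. If the removed half disks are small enough, then $\delta_i\leq C\epsilon_i^2e^{-2d}$. For large $i$ we obtain $c\,\epsilon_i\epsilon_i'\leq C\epsilon_i^2e^{-2d}$ with constants independent of $d$, and (ii) follows.
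\end{proof}

The lemma applies also on $H$, by using a logarithmic coordinate centered at a point which is not an atom.

\begin{proposition} \label{prop:atoms}
If the limit of a blow-up sequence has an atom, then $\rho_\infty\equiv0$ and every atom has mass $2\pi$. If the sequence is on $H$, or if its rectangles are separating, then there is at most one atom.
\end{proposition}

\begin{proof}
Suppose that an atom $p$ has mass at least $4\pi$. Let $p_i$ be a maximum point of $\rho_i$ near $p$, and let $\epsilon_i=1/\rho_i(p_i)$. Choose $r_i$ so that the interval of radius $r_i$ about $p_i$ has mass $3\pi$. Then $r_i\to0$, and $\epsilon_i/r_i\to0$ because the bubble has mass $2\pi$.

Magnifying by $1/r_i$ gives a blow-up sequence on $H$. Its limit has an atom at $0$ with mass between $2\pi$ and $3\pi$, hence equal to $2\pi$. The limit is purely atomic by Lemma \ref{lemma:bubble}(i). Since $[-1,1]$ has mass at least $3\pi$, there is a second atom. By the choice of $p_i$, it carries a bubble whose scale is at least that of the bubble at $0$. This contradicts Lemma \ref{lemma:bubble}(ii).

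So every atom has mass $2\pi$, and Lemma \ref{lemma:bubble}(i) gives $\rho_\infty\equiv0$. In the separating case, two atoms would give both $\epsilon_i'/\epsilon_i\to0$ and $\epsilon_i/\epsilon_i'\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:local}]
Suppose that $\mu_i([-1,1])\to\infty$. Among the intervals $[x-r,x+r]\subset[-\frac32,\frac32]$ of mass $3\pi$, choose one which maximizes $(\frac32-|x|)/r$. This maximum tends to infinity. Rescale so that the chosen interval becomes $[-1,1]$. For large $i$, any given interval of radius $1/4$ then has mass less than $3\pi$. We obtain a blow-up sequence on $H$ whose limit has total mass at least $3\pi$ and at most linear growth. But by Propositions \ref{prop:atoms} and \ref{prop:round} this limit is a single atom or is round, and in both cases its mass is $2\pi$. This proves the estimate.

For a fixed conformal class, $\p M$ is covered by finitely many such segments. So the length of a maximizer is bounded independently of $k$, while $L\geq2\pi k$ by (\ref{equation:gap}).
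\end{proof}

\section{Long rectangles} \label{section:rectangles}

In this section we consider rectangles $S(-3,l+3)$ in maximizers, where $l$ may be arbitrarily large. By Theorem \ref{theorem:local} we have $\mu[s,s+1]\leq C$ whenever $[s,s+1]\subset[-2,l+2]$. So any sequence of such rectangles, centered at points whose distance from the ends tends to infinity, contains a blow-up sequence. We first show that the mass cannot be spread thinly.

\begin{lemma} \label{lemma:heavy}
There is a universal $\vartheta>0$ with the following property. If $b-a\geq1$ and $\mu[s,s+1]\leq\vartheta$ whenever $[s,s+1]\subset[a,b]$, then $\mu[a,b]<1$.
\end{lemma}

\begin{proof}
Let $\vartheta=d^{-2}$ for a large integer $d$. Each interval of length $d$ in $[a,b]$ has mass at most $1/d$. If $\mu[a,b]\geq1$, there is an interval $I\subset[a+d,b-d]$ of mass $1/2$. Let $\chi'(s)$ equal $1$ on $I$ and decrease linearly to $0$ at distance $d/2$ from $I$. Let $\chi(s)$ increase linearly from $0$ at distance $d/2$ to $1$ at distance $d$. Both $-Q(\chi')$ and $\cost(\chi)$ equal $1/2+O(1/d)$, which contradicts Corollary \ref{cor:cost}(iii).
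\end{proof}

The next proposition finds a disk in any rectangle of large mass. Its proof uses holomorphic test functions as in \cite{HPS}, and examines what happens when the resulting inequality is nearly an equality.

\begin{proposition} \label{prop:disk}
Suppose that $\mu_i[0,l_i]\to\infty$. Along a subsequence there are points $s_i$ with $\mu_i[0,s_i]\to\infty$ and $\mu_i[s_i,l_i]\to\infty$ such that the limit centered at $s_i$ is either round, or nonzero and purely atomic.
\end{proposition}

\begin{proof}
Let $[a,b]=[a_i,b_i]$ be the middle third of $[0,l_i]$ with respect to mass. If $\rho_i$ is unbounded on $[a,b]$, we center at a maximum point. The limit then has an atom, and Proposition \ref{prop:atoms} applies. So assume that $\rho_i$ is bounded on $[a,b]$.

By Lemma \ref{lemma:heavy} there are $N=N_i\to\infty$ disjoint intervals $(y_n,y_n+1)$ in $[a,b]$ of mass greater than $\vartheta$. After discarding some of them we may assume that their distance from $a$ and $b$ tends to infinity. Fix a nonzero smooth function $\psi\geq0$ supported in $(0,1)$, and put $\psi_n(s)=\psi(s-y_n)$.

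Let $j=\ind(S(a-1,b+1))$. Let $\chi(s)$ be a smooth cut-off function with bounded derivatives which is supported in $(a-1,b+1)$ and equals $1$ on $[a,b]$. By Corollary \ref{cor:cost}(ii),
\begin{equation} \label{equation:j}
   2\pi j\leq\int\chi^2\,d\mu_i+C.
\end{equation}
For a bounded holomorphic function $F$ on $S$, the function $|F|^2$ is dominated by the Poisson integral of its boundary values. Hence
\begin{equation} \label{equation:cutF}
\begin{split}
   Q(\chi F)&=\int_S\big(\chi^2|\nabla F|^2-\chi\chi''|F|^2\big)-\int_{\p S}\chi^2|F|^2\,d\mu_i\\
   &\leq E(F)-\int_{\p S}(\chi^2\rho_i-\kappa)|F|^2\,ds,
\end{split}
\end{equation}
where $\kappa=C(\operatorname{sech}(s-a)+\operatorname{sech}(s-b))$. Define
\[
   \nu=\Big(\chi^2\rho_i-\kappa+\alpha\sum_n\psi_n\Big)ds,
\]
where $\alpha\geq0$ is the least number such that $\nu(\p S)=2\pi j'$ for an integer $j'\geq j$. By (\ref{equation:j}), $\alpha\leq C/N$.

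Identify $S$ with the unit disk, with coordinate $\zeta$. Then $\nu$ is a smooth signed measure on the circle. Let $\theta$ be a primitive of $\nu$, so that $e^{i\theta}$ has winding number $j'$. We may write $e^{i\theta}=\zeta^{j'}h/\bar h$ with $h$ holomorphic, smooth, and nowhere zero on $\overline\D$. For a polynomial $q$ of degree at most $j'$ let $F=qh$. Then $G=e^{-i\theta}F$ extends antiholomorphically to the disk, and by Stokes' theorem
\[
   E(F)=\im\int_{\p\D}\bar F\,dF=\int_{\p\D}|G|^2\,d\nu-E(G).
\]
The functions $\chi F$ form a complex vector space of dimension $j'+1>j$, so $Q(\chi F)\geq0$ for some $F\neq0$. For this $F$, (\ref{equation:cutF}) gives
\[
   E(G)\leq\alpha\sum_n\int_{\p S}\psi_n|G|^2\,ds.
\]
Since $\sum_ne^{-|s-y_n|/2}$ is bounded, we can choose $n$ and normalize $F$ so that
\[
   \int_{\p S}\psi_n|G|^2\,ds=1,\qquad \int_Se^{-|s-y_n|/2}|\nabla G|^2\leq C\alpha.
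\]

We center at $s_i=y_n$ and let $i\to\infty$. The limit $\mu_\infty$ is nonzero and has a bounded smooth density, and $\nu\to\mu_\infty$ locally. Since $\alpha\to0$, the Poincar\'e and trace inequalities on successive unit rectangles show that $G$ converges in $L^1(\p S,e^{-|s|}ds)$ to a nonzero constant. So $F=e^{i\theta}G$ converges in the same norm to a nonzero multiple of $e^{i\theta_\infty}$, where $\theta_\infty$ is a primitive of $\mu_\infty$ on each side of $S$. By the Poisson formula, $e^{i\theta_\infty}$ is the boundary value of a bounded holomorphic function $F_\infty$. Thus $\mu_\infty=|F_\infty'|\,ds$, and $\mu_\infty$ is round by Proposition \ref{prop:round}.
\end{proof}

\begin{theorem} \label{theorem:separating}
There is a universal constant $C$ such that $\mu[0,l]\leq C$ for every separating rectangle $S(-3,l+3)$ in a maximizer.
\end{theorem}

\begin{proof}
Suppose not, and translate so that the points $s_i$ of Proposition \ref{prop:disk} are at $0$. By Proposition \ref{prop:atoms} the limit has total mass $2\pi$. Either it is round and we put $\epsilon=1$, or it is a single atom with a bubble of scale $\epsilon=\epsilon_i$. In both cases there are visible half disks of radius $\epsilon$ at bounded distance from $0$.

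Fix $D$ so that $\mu_\infty$ has mass less than $\vartheta/2$ outside $[-D+1,D-1]$. Let
\[
   T_+=\inf\{s\geq D:\ \mu_i[s,s+1]>\vartheta\},
\]
and define $-T_-$ in the same way on the left. These numbers exist by Lemma \ref{lemma:heavy}, and they tend to infinity. The same lemma gives $\mu_i[-T_-,T_+]<2\pi+3$ for large $i$. In particular the distance of $\pm T_\pm$ from the ends tends to infinity. The limit centered at $T_+$ is nonzero. We fix a large $d$ and distinguish two cases, according to Proposition \ref{prop:atoms}.

{\em Case 1: the limit has a positive density.} There are visible half disks of radius $\epsilon_+=1$ at $T_+$. We let $\Omega_i$ end at $s=T_+-d$, and let $\chi_i$ increase linearly on $[T_+-d,T_+]$. By (\ref{equation:decay}) this side contributes at most
\[
   C\epsilon^2e^{-2T_++2d}=o(\epsilon\,\epsilon_+e^{-T_+})
\]
to $\delta_i$ as $i\to\infty$.

{\em Case 2: the limit is a single atom, with a bubble of scale $\epsilon_+$.} Lemma \ref{lemma:bubble}(i), applied to this atom, gives $\epsilon e^{-T_+}\leq C\epsilon_+$. We let $\Omega_i$ end at $s=T_++d$, and we remove from it the half disk of radius $e^{-d}$ about the atom. We let $\chi_i$ increase linearly on $[T_++d,T_++2d]$. Inside the removed half disk we take $\chi_i$ to be a logarithmic cut-off function of small energy which equals $1$ near the atom. This side contributes at most
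\[
   C\epsilon^2e^{-2T_+-2d}\leq Ce^{-2d}\,\epsilon\,\epsilon_+e^{-T_+}
\]
to $\delta_i$.

We treat the left side in the same way. For large $d$ and $i$ we have $\cost(\chi_i)<4\pi$. All of the cross-cuts separate, and the visible half disks at $\pm T_\pm$ lie in $R_i$. Put $\Gamma_i=\epsilon(\epsilon_+e^{-T_+}+\epsilon_-e^{-T_-})$. Proposition \ref{prop:removal} and (\ref{equation:barrier}) give
\[
   c\,\Gamma_i\leq w_i(0)\leq C\big(e^{-2d}+o(1)\big)\Gamma_i
\]
with $c$ and $C$ independent of $d$. This is a contradiction when $d$ is large.
\end{proof}

\begin{corollary} \label{cor:cut}
Suppose that $\mu_i[0,l_i]\to\infty$. Then for large $i$ the surface $M_i'$ obtained by cutting $M_i$ along a cross-cut of the rectangle is connected, and along a subsequence
\[
   L_i\leq\sigma_{k_i-1}^*(M_i')+2\pi+o(1).
\]
\end{corollary}

\begin{proof}
The first statement is Theorem \ref{theorem:separating}. Center the rectangles as in Proposition \ref{prop:disk}, and let $\eta>0$. We claim that for large $i$ there are cut-off functions $\chi$ and $\chi'$ such that $\chi\chi'=0$, $\chi$ vanishes near a cross-cut of the rectangle, and
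\[
   \cost(\chi)\leq2\pi+\eta,\qquad Q(\chi')<0.
\]
If the limit is round, we take slowly varying functions of $s$, with $\chi'=1$ on a long interval about $0$ and $\chi=1$ outside a much longer one. If the limit is purely atomic, we choose one atom $p$, which has mass $2\pi$. We let $\chi'$ be a logarithmic cut-off function about $p$, and we take $\chi$ as in the proof of Lemma \ref{lemma:bubble}(ii). This proves the claim.

It follows that $\ind(\{\chi>0\})\leq k_i-1$. We realize $M_i'$ as a smooth subdomain of $M_i$ which contains a neighborhood of the support of $\chi$. Applying Lemma \ref{lemma:localization} on $M_i'$ to the restriction of $\mu_i$ to this support, we obtain $L_i-2\pi-\eta\leq\sigma_{k_i-1}^*(M_i')$.
\end{proof}

\section{Higher Steklov eigenvalues for surfaces of arbitrary topology} \label{section:proofs}

In this section we prove Theorems \ref{theorem:main} and \ref{theorem:planar}. We use two consequences of the gluing theorems \cite[Theorems 1.1 and 4.8]{FS4}. If $M$ is obtained from a connected surface $M'$ by attaching a band, then
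\begin{equation} \label{equation:band}
   \sigma_k^*(M)\geq\sigma_k^*(M').
\end{equation}
If $M$ is a boundary connected sum of $M_1$ and $M_2$, and $j,j'\geq1$, then
\begin{equation} \label{equation:sum}
   \sigma_{j+j'}^*(M)\geq\sigma_j^*(M_1)+\sigma_{j'}^*(M_2).
\end{equation}
We denote the first Betti number of $M$ by $\beta$.

\begin{lemma} \label{lemma:cover}
There is a universal constant $C$ such that, in every conformal class, $\p M$ is covered by at most $C(\beta+1)$ sets of the following two kinds: the segment $[-1,1]$ in a half disk chart of radius $2$, and the set $[0,l]\times\{0,\pi\}$ in a rectangle $S(-3,l+3)$.
\end{lemma}

\begin{proof}
This is clear for the disk. An annulus or M\"obius band is conformal to a flat cylinder $[-T,T]\times S^1$ or its quotient. We use a bounded number of rectangles if $T\leq1/10$, and a bounded number of half disks otherwise.

If $\beta\geq2$, then $M$ is the quotient of its complex double, a closed hyperbolic surface of genus $\beta$, by an orientation reversing isometric involution with fixed set $\p M$. Fix a small universal $r_0$. At a point of $\p M$ where the injectivity radius is at least $r_0$, the ball of radius $r_0$ projects to a half disk chart. The double has area $4\pi(\beta-1)$, so these points are covered by $C\beta$ sets of the first kind.

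By the collar theorem \cite{B}, the remaining points lie in the collars of at most $3\beta-3$ short geodesics, at large conformal distance from the ends of the collars. A collar which meets $\p M$ is invariant, and the involution acts on it by reflection either in the central geodesic or in two opposite generators. In the first case the central geodesic is covered by a bounded number of sets of the first kind. In the second case the quotient of the collar is a rectangle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
The numbers $e_k(M)=\sigma_k^*(M)-2\pi k$ are finite by \cite{K1} and \cite{M}, and they are nondecreasing in $k$ by Theorem \ref{theorem:petrides}. We show by induction on $\beta$ that they are eventually constant. For the disk they are all zero.

Suppose that $e_k(M)>e_{k-1}(M)$ for infinitely many $k$. For each such $k$ choose a conformal class with
\[
   \sigma_k^*(M,[g])>\max\Big\{\sigma_{k-1}^*(M)+2\pi,\ \sigma_k^*(M)-\frac1k\Big\}.
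\]
By Theorem \ref{theorem:petrides} this class contains a maximizer. The boundary lengths of these maximizers tend to infinity. By Theorem \ref{theorem:local} and Lemma \ref{lemma:cover}, they contain rectangles whose mass tends to infinity. Corollary \ref{cor:cut} then gives, along a subsequence,
\[
   e_k(M)\leq e_{k-1}(M')+o(1).
\]
Here $M'$ is connected with first Betti number $\beta-1$, and we may assume that its topological type is fixed. Let $k'=k_0(M')$ be given by the induction hypothesis. Using (\ref{equation:band}) we obtain
\[
   \lim_{k\to\infty}e_k(M)\leq e_{k'}(M')\leq e_{k'}(M).
\]
So $e_k(M)$ is constant for $k\geq k'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:planar}]
If $\sigma_k^*(M)$ is attained, then $M$ carries a maximizer with $L=\sigma_k^*(M)$. If $\sigma_k^*(M)>\sigma_{k-1}^*(M)+2\pi$, then by Theorem \ref{theorem:petrides} it carries a maximizer for $\sigma_k$ with $L\geq\sigma_k^*(M)-1$. So if the theorem is false, there are such surfaces $M_i$ and maximizers with
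\[
   k_i/m_i\to\infty,\qquad L_i\geq\sigma_{k_i}^*(M_i)-1.
\]
We have $\beta_i\leq m_i$ and $L_i\geq2\pi k_i$. By Theorem \ref{theorem:local} and Lemma \ref{lemma:cover} there are rectangles whose mass tends to infinity, and Corollary \ref{cor:cut} gives
\begin{equation} \label{equation:upper}
   \sigma_{k_i}^*(M_i)\leq\sigma_{k_i-1}^*(M_i')+2\pi+1+o(1).
\end{equation}

The surface $M_i$ is obtained from $M_i'$ by attaching a band. If the band joined two different boundary components of $M_i'$, then $M_i$ would contain a torus or Klein bottle with one hole. This is impossible in a sphere or projective plane. So $M_i$ is the boundary connected sum of $M_i'$ and an annulus or M\"obius band. By \cite{FS3} these have $\sigma_1^*=4\pi/T_{1,0}$ and $\sigma_1^*=2\pi\sqrt3$ respectively, where $T_{1,0}<1.2$ is the positive solution of $t=\coth t$. Both values exceed $10$. Hence (\ref{equation:sum}) gives $\sigma_{k_i}^*(M_i)\geq\sigma_{k_i-1}^*(M_i')+10$, which contradicts (\ref{equation:upper}).
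\end{proof}

\begin{remark} \label{remark:sharp}
The sphere with $m\geq2$ holes is a boundary connected sum of $m-1$ annuli. So (\ref{equation:sum}) gives
\[
   e(M)\geq(m-1)\Big(\frac{4\pi}{T_{1,0}}-2\pi\Big)>\frac{4\pi}3(m-1).
\]
On the other hand $\sigma_k^*(M)\leq8\pi k$ by \cite{GKL}, so $e_k(M)\leq6\pi k$. The formula of Theorem \ref{theorem:main} therefore fails for every $k\leq2(m-1)/9$. Together with Theorem \ref{theorem:planar}, this shows that the least possible $k_0(M)$ is comparable to $m$.
\end{remark}

\begin{remark} \label{remark:open}
Suppose that $e(M)>e(M')$ for every connected surface $M'$ obtained by cutting $M$ along a cross-cut. Then the proof of Theorem \ref{theorem:main} shows that $\sigma_k^*(M)$ is attained for only finitely many $k$. By (\ref{equation:sum}) this strict inequality holds whenever the band which restores $M$ has both ends on one boundary component of $M'$. We leave the following questions open.
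\begin{enumerate}
\item[(i)] Does $e$ increase strictly when a band joins two different boundary components?
\item[(ii)] For the sphere with $m$ holes, is $e(M)=(m-1)(4\pi/T_{1,0}-2\pi)$, the value given by $m-1$ critical catenoids?
\end{enumerate}
\end{remark}

\end{document}
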